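# A Single-Exponential Approximation Scheme for Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that treewidth can be approximated arbitrarily well in single-exponential time. Given an $n$-vertex graph of treewidth at most $k$ and $0<\varepsilon\le 1$, our randomized algorithm finds a tree decomposition of width at most $(1+\varepsilon)k$ in time $2^{O(k/\varepsilon^2)}n^{O(1)}$ and polynomial space. The best published ratio for running time $2^{O(k)}n^{O(1)}$ is $2$, by Korhonen [FOCS 2021], while the approximation scheme of Korhonen and Lokshtanov [STOC 2023] takes time $k^{O(k/\varepsilon)}n^{O(1)}$.

We obtain this by combining the framework of Korhonen and Lokshtanov with an idea resembling the one behind the approximate Turing kernels of Hols, Kratsch, and Pieterse [ESA 2020]: cut off a piece of a tree decomposition that is neither too small nor too large, and accept a small loss for doing so. We apply this idea to an unknown optimal decomposition, in such a way that the losses do not add up.

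## 1 Introduction

A large number of NP-hard graph problems can be solved in time $2^{O(k)}n^{O(1)}$ once a tree decomposition of width $k$ is available [9]. Finding an optimal decomposition is itself NP-hard [1]. It is therefore a basic question how good a decomposition one can find within the same *single-exponential* time bound.

In polynomial time, one can find a decomposition of width $O(k\sqrt{\log k})$ for a graph of treewidth $k$ [11], and Bonnet [7] recently showed that achieving any constant ratio is NP-hard. An optimal decomposition can be computed in time $2^{O(k^3)}n$ by the algorithm of Bodlaender [3]. Downey and Fellows [10, Chapter 6.3] asked whether the dependence on $k$ can be lowered to $2^{O(k)}$. Korhonen and Lokshtanov [14] lowered it to $2^{O(k^2)}$, and $2^{o(k)}$ is impossible under the Exponential Time Hypothesis [6].

Single-exponential algorithms have long been known if one settles for an approximation. Robertson and Seymour [17] obtained ratio $4$, Bodlaender et al. [4] obtained ratio $5$ with a linear dependence on $n$, and Korhonen [13] improved the latter ratio to $2$. The first approximation algorithm to go below $2$ is due to Korhonen and Lokshtanov [14]. It achieves ratio $1+\varepsilon$ in time $k^{O(k/\varepsilon)}n^4$, which is not single-exponential for any fixed $\varepsilon$. This leaves the approximate version of the question of Downey and Fellows: can every ratio above $1$ be achieved in time $2^{O(k)}n^{O(1)}$?

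Our approach to this question has a parallel in lossy preprocessing. Hols, Kratsch, and Pieterse [12] obtain approximate Turing kernels by descending in a tree decomposition until the piece below the current bag has a size, suitably measured, in a prescribed window. They cut off this piece and handle it separately. One end of the window limits the resulting loss to an $\varepsilon$-fraction, and the other end makes the piece easy to handle.

**Our results.** We answer the question positively, using randomization.

**Theorem 1.** *There is a randomized algorithm that, given an $n$-vertex graph $G$, an integer $k$, and a rational $0<\varepsilon\le1$, runs in time $2^{O(k/\varepsilon^2)}n^{O(1)}$ and polynomial space, and either outputs a tree decomposition of $G$ of width at most $(1+\varepsilon)k$ or fails. If $G$ has treewidth at most $k$, it fails with probability at most $2^{-n}$.*

We work in the framework of Korhonen and Lokshtanov [14]. They reduce the problem to decomposing the part of the graph that lies between $O(1/\varepsilon)$ terminal cliques. These cliques are enlarged step by step, and progress is measured by the flow between them. There are $O(k/\varepsilon)$ steps along a branch of the recursion. Each step has $k^{O(1)}$ options, because it must agree with the way in which an optimal decomposition leaves the clique.

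To reduce the number of options, we cut off a piece of the optimal decomposition in which about $\varepsilon k$ vertices of the clique are forgotten, and we replace this piece by one oversized leaf bag. Since the piece is not too large, this costs only $O(\varepsilon k)$ in width. Since it is not too small, a random vertex of the clique is forgotten in it with probability $\Omega(\varepsilon)$. We may then add *any* neighbor of that vertex to the clique. This increases the flow, and the only harm is that the oversized bag grows by one. After about $\varepsilon k$ such steps, we can afford to guess the boundary of the piece, which removes the oversized bag from the instance. The error thus never spreads to the other bags.

The terminal cliques, the splitting and merging operations, the flow measure, and the use of important separators all come from [14]. The new ingredients are the oversized leaves, the random growth step, and the delayed cut-off.

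**Overview.** Section 2 collects the tools that we need. In Section 3 we define the instances of our recursion and give four operations on them. In Section 4 we combine these operations into an algorithm and prove Theorem 1.

## 2 Preliminaries

Graphs are finite, simple, and undirected. A path may consist of a single vertex, and disjoint always means vertex-disjoint. A set $S$ *separates* $A$ from $B$ if it meets every path from $A$ to $B$. In particular, such a set contains $A\cap B$, and both $A$ and $B$ are examples. By Menger's theorem, the minimum size of such a set equals the maximum number of disjoint paths from $A$ to $B$.

A *separation* of $G$ is a pair $(P,Q)$ with $P\cup Q=V(G)$ and no edge between $P\setminus Q$ and $Q\setminus P$. We write $G\oplus S$ for the graph obtained by turning $S$ into a clique.

**Treewidth.** A *tree decomposition* of $G$ consists of a tree $T$ and *bags* $X_t\subseteq V(G)$ for $t\in V(T)$, such that every edge lies in a bag and the nodes containing any given vertex form a non-empty subtree. Its *width* is $\max_t|X_t|-1$, and the *treewidth* of $G$ is the smallest possible width. Every tree decomposition can be made *nice* without increasing its width [9]. We only use that $T$ is then rooted, that every node has at most two children, and that every vertex $v$ has its own *forget node*, which is the parent of the topmost node containing $v$.

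**Partial decompositions.** We will mostly use decompositions that need not contain all vertices.

**Definition 2.** Let $T$ be a tree with bags $X_t\subseteq V(G)$. The *adhesion* of an edge $st$ of $T$ is $X_s\cap X_t$. Its two *sides* are the unions of the bags in the two components of $T-st$. We call $(T,\{X_t\})$ a *partial decomposition* of $G$ if the adhesion of every edge separates its two sides.

Every tree decomposition is a partial decomposition, and a partial decomposition remains one when edges of $G$ are deleted. By considering one-vertex paths, we see that each adhesion equals the intersection of the two sides. A vertex is *private* to $t$ if $X_t$ is the only bag containing it. For a leaf $t$, these are exactly the vertices of $X_t$ outside the adhesion at $t$.

**Lemma 3.** *Each of the following operations turns a partial decomposition into a partial decomposition.*

- *(a) Deleting a leaf, deleting private vertices from the bag of a leaf, or contracting an edge of $T$ and uniting its two bags.*
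- *(b) Adding to $X_t$ a neighbor $u$ of a vertex $w$ that is private to $t$.*
- *(c) Replacing $G$ by $G\oplus S$, where $S$ is a subset of a bag.*
- *(d) Replacing $G$ by a minor $H$ with branch sets $(B_h)_{h\in V(H)}$, and every bag $X_t$ by $\{h\mid B_h\cap X_t\neq\emptyset\}$.*

*Operations (a)–(c) do not change the adhesion of any remaining edge. Operation (d) does not increase the size of any bag or adhesion.*

*Proof.* Fix a remaining edge of $T$, and let $Y$ be its old adhesion. A set that lies in both bags of this edge and separates its sides must equal its adhesion. For (a)–(c), it therefore suffices to show that $Y$ still separates the sides.

In (a), the sides do not grow. In (b), the vertex $u$ joins the side containing $w$, and $w\notin Y$. A path from $u$ to the other side that avoids $Y$ would give such a path from $w$.

For (c), suppose that $G\oplus S$ has a path between the sides that avoids $Y$, and take a shortest one. None of its inner vertices lies in a bag. It must use a new edge, so it consists of this edge alone. Its two ends then share a bag. Hence one of them lies in both sides, and thus in $Y$, a contradiction.

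For (d), let $Y':=\{h\mid B_h\cap Y\ne\emptyset\}$. This set lies in both new bags. The branch sets along a path between the new sides form a connected subgraph of $G$ that meets both old sides, so one of them meets $Y$. Thus $Y'$ separates the new sides and is the new adhesion. The size bounds hold because the branch sets are disjoint. ∎

Partial decompositions can also be glued along a separation.

**Lemma 4.** *Let $(P,Q)$ be a separation of $G$ and let $S:=P\cap Q$. Take partial decompositions of $G[P]$ and $G[Q]$, each with a bag containing $S$. Joining these two nodes by an edge gives a partial decomposition of $G$.*

*Proof.* The new edge has adhesion $S$, which separates $P$ from $Q$. By symmetry, it remains to consider an edge in the decomposition of $G[P]$. Let $U$ and $U'$ be its old sides, where $U'\supseteq S$ is the side with the joined node. The new sides are $U$ and a subset of $U'\cup Q$. Follow a path from $U$ to $U'\cup Q$ up to its first vertex in $U'\cup Q$. This segment lies in $P$, so it ends in $P\cap(U'\cup Q)=U'$. Hence it meets the adhesion. ∎

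The *torso* of $X\subseteq V(G)$ is the graph on $X$ in which two vertices are adjacent if $G$ has a path between them with no inner vertex in $X$. We use the following improvement theorem, which generalizes arguments from [2, 13].

**Theorem 5** ([14, Sections 2.1 and 5]). *There is a polynomial-time algorithm that, given $G$, a tree decomposition of $G$ with a largest bag $W$, a set $X\supseteq W$, and a tree decomposition of the torso of $X$ of width at most $|W|-2$, outputs a tree decomposition of $G$ of width at most $|W|-1$ with strictly fewer bags of size $|W|$.*

Observe that a partial decomposition is a tree decomposition of the torso of the union $X$ of its bags. Indeed, since adhesions are intersections of sides, the nodes containing $v\in X$ form a subtree $T_v$. If $T_u$ and $T_v$ are disjoint, then an edge of $T$ between them has an adhesion that separates $u$ from $v$ and lies in $X\setminus\{u,v\}$. So $uv$ is not an edge of the torso.

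**Important separators.** Let $S$ separate $D$ from $Z$ in a graph $H$, and let $R(S)$ be the set of vertices reachable from $D\setminus S$ in $H-S$. We call $S$ an *important $(D,Z)$-separator* if it is inclusion-minimal and no set $S'$ separating $D$ from $Z$ satisfies $|S'|\le|S|$ and $R(S')\supsetneq R(S)$.

**Theorem 6** ([8, 15], cf. [9, Chapter 8]). *There are at most $4^s$ important $(D,Z)$-separators of size at most $s$. They can be listed in time $4^sn^{O(1)}$ and polynomial space.*

The next lemma is a standard pushing argument (cf. [14]).

**Lemma 7.** *Let $S_0$ separate $D$ from $Z$ in $H$. There is an important $(D,Z)$-separator $S$ with $|S|\le|S_0|$ such that $H[R(S)\cup S]$ contains $|S|$ disjoint paths from $S_0$ to $S$.*

*Proof.* Among the sets $S$ that separate $D$ from $Z$ and satisfy $R(S)\supseteq R(S_0)$, choose one of minimum size and, subject to this, with $R(S)$ maximal. Then $S$ is important and $|S|\le|S_0|$. Let $H':=H[(R(S)\cup S)\setminus R(S_0)]$, and note that $S\subseteq V(H')$.

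If the paths do not exist in $H'$, then some $F\subseteq V(H')$ with $|F|<|S|$ separates $S_0\cap V(H')$ from $S$ in $H'$. Take any path from $D$ to $Z$ and stop it at its first vertex in $S$. Consider the longest final segment of the stopped path that avoids $R(S_0)$. This segment lies in $H'$ and starts in $S_0$, so it meets $F$. Thus $F$ separates $D$ from $Z$. Since $F$ avoids $R(S_0)$, we also have $R(F)\supseteq R(S_0)$. This contradicts the choice of $S$. ∎

## 3 Operations on instances

In this section we describe the individual steps of the algorithm. Fix integers $1\le d\le k$; we will later choose $d$ close to $\varepsilon k/5$. Let
$$K:=k+1+2d,\qquad L:=K+3d,\qquad q:=\lfloor (L+1)/d\rfloor+1 .$$

**Definition 8.** An *instance* $I=(G,\mathcal A,c)$ consists of a graph $G$, a non-empty list $\mathcal A$ of at most $q$ cliques of $G$, called *ports*, and a *counter* $c(A)\in\{0,\dots,d\}$ for every port $A$. Ports have at most $L$ vertices and may overlap, coincide, or be empty. A *solution* is a partial decomposition of $G$ with bags of size at most $L$ in which every port is contained in a bag.

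We call an instance *trivial* if the union of its ports has at most $L$ vertices. This union is then a solution with one bag. Note that a non-trivial instance has at least two ports.

The algorithm only has to find a solution if a somewhat better decomposition exists. The following definition is the invariant that keeps the errors from adding up.

**Definition 9.** A *witness* for $I$ is a partial decomposition of $G$ with distinct leaves $t_A$ for $A\in\mathcal A$, such that

1. $A\subseteq X_{t_A}$ and $|X_{t_A}|\le K+d+c(A)$ for every port $A$, and
2. all other bags, and all adhesions, have size at most $K$.

The nodes other than the leaves $t_A$ are called *ordinary*.

We first show how to obtain an instance with a witness. A similar grouping is used in [14], and we obtain it by a descent like the one in [12].

**Lemma 10.** *Let $G$ have treewidth at most $k$, and let $W\subseteq V(G)$ with $|W|=L+1$. Then $W$ can be partitioned into at most $q$ sets of size at most $2d$, such that turning these sets into cliques and using them as ports with counter $0$ gives an instance with a witness.*

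*Proof.* Take a nice tree decomposition of width at most $k$, and mark the forget nodes of the vertices in $W$. While at least $d$ marks remain, descend from the root to a node whose remaining subtree has at least $d$ marks, but whose children all have fewer than $d$ marks in theirs. This subtree has at most $2d$ marks. Remove it and repeat. Together with what is left at the end, this partitions the tree into at most $q$ subtrees.

For each subtree containing a mark, let $A$ be the set of vertices of $W$ forgotten in it, and add $A$ to all of its bags. The nodes containing a given vertex still form a subtree, since its forget node is adjacent to a node containing it. All bags now have size at most $K$, and every set $A$ lies in a bag. Attaching a leaf with bag $A$ to such a bag, for every $A$, gives a witness. ∎

To measure progress, let $\bar A$ be the union of the ports other than $A$, and let $\lambda(A)\le|A|$ be the maximum number of disjoint paths from $A$ to $\bar A$. Define
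$$\Phi(I):=\sum_{A\in\mathcal A}\bigl(2L-\lambda(A)\bigr),\qquad \mu(I):=3\Phi(I)+2d\,|\mathcal A|+\sum_{A\in\mathcal A}c(A).$$
Every port contributes between $L$ and $2L$ to $\Phi$. We measure the size of an instance by $m(I)$, defined as one plus the number of pairs of non-adjacent vertices. Our operations only delete vertices and add edges, so they never increase $m$.

The next lemma shows that discarding one side of a separation does not undo any progress.

**Lemma 11.** *Let $(P,Q)$ be a separation of $G$ such that $S:=P\cap Q$ has size at most $L$. Suppose that $\mathcal A$ is partitioned into non-empty lists $\mathcal A_P$ and $\mathcal A_Q$ of ports contained in $P$ and $Q$, respectively. Let $I'$ be an instance with graph $G[Q]\oplus S$ whose ports are $S$ and those in $\mathcal A_Q$. Then $\Phi(I')\le\Phi(I)$.*

*Proof.* Let $B\in\mathcal A_Q$. Every path from $B$ to $\bar B$ can be stopped at its first vertex in $S$ or in another port of $\mathcal A_Q$, and it then lies in $Q$. Hence $\lambda(B)$ does not decrease.

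If $|\mathcal A_P|\ge2$, then these ports contributed at least $2L$, while $S$ contributes at most $2L$. If $\mathcal A_P$ consists of a single port $A$, then every path from $A$ to $\bar A$ has a final segment that starts in $S$ and lies in $Q$. In this case, $\lambda(S)$ in $I'$ is at least $\lambda(A)$ in $I$. ∎

### 3.1 Splitting

Our first operation is the safe separation rule of [14], which goes back to Bodlaender and Koster [5]. A *split* of $I$ consists of two ports $A,B$ and a separation $(P,Q)$ such that

- $A\subseteq P$ and $B\subseteq Q$,
- $P\setminus Q$ and $Q\setminus P$ are non-empty, and
- $S:=P\cap Q$ is a smallest set separating $A$ from $B$.

Every port is a clique and therefore lies in $P$ or in $Q$. Partition the ports accordingly into $\mathcal A_P\ni A$ and $\mathcal A_Q\ni B$. Let $I_Q$ be the instance with graph $G[Q]\oplus S$, the ports of $\mathcal A_Q$ with their counters, and the port $S$ with counter $c(A)$. Define $I_P$ symmetrically, giving $S$ the counter $c(B)$.

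**Lemma 12.** *In polynomial time, one can find a split or decide that none exists. Every split has the following properties.*

1. *$\mu(I_P),\mu(I_Q)\le\mu(I)$ and $m(I_P)+m(I_Q)\le m(I)$.*
2. *Solutions for $I_P$ and $I_Q$ can be joined by an edge to form a solution for $I$.*
3. *If $I$ has a witness, then so do $I_P$ and $I_Q$.*

*Proof.* For all ports $A,B$ and vertices $x,y$, compute a smallest set that avoids $x,y$ and separates $A\cup\{x\}$ from $B\cup\{y\}$, if there is one. A split exists exactly if one of these sets is a smallest set separating $A$ from $B$.

The bound on $\mu$ follows from Lemma 11, as neither the number of ports nor the sum of the counters increases. Since $S$ becomes a clique, no non-adjacent pair occurs in both new instances, and a pair from $(P\setminus Q)\times(Q\setminus P)$ occurs in neither. This gives the bound on $m$. The second property follows from Lemma 4.

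For the third property, take $|S|$ disjoint paths from $A$ to $B$. Each contains exactly one vertex of $S$, and its initial segment up to this vertex lies in $P$. View $G[Q]$ as a minor of $G$, using these segments as branch sets for the vertices of $S$ and singletons for all other vertices. Apply Lemma 3(d) to the witness. The bag of $t_A$ now contains $S$, and the ports of $\mathcal A_Q$ are still contained in their leaves. Delete the leaves of the ports in $\mathcal A_P$ other than $A$, and turn $S$ into a clique. By Lemma 3(a) and (c), this is a witness for $I_Q$ with $t_S:=t_A$. The argument for $I_P$ is symmetric. ∎

### 3.2 Cutting off

When the counter of a port reaches $d$, its leaf may not grow any further. We then guess the boundary of this leaf and cut off everything behind it.

Let $I$ be non-trivial and let $A$ be a port with $c(A)=d$. Choose $D\subseteq A$ and let $H:=G-(A\setminus D)$. Choose an important $(D,\bar A\cap V(H))$-separator $S$ in $H$ of size at most $L-|A|$, and let $Y:=(A\setminus D)\cup S$. The corresponding *cut-off at $A$* is the instance with graph $(G-R(S))\oplus Y$ in which $A$ is replaced by the port $Y$ with counter $0$.

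**Lemma 13.** *There are at most $8^L$ cut-offs at $A$, and they can be listed in time $8^Ln^{O(1)}$ and polynomial space. They have the following properties.*

1. *Every cut-off $I'$ satisfies $\mu(I')\le\mu(I)-d$.*
2. *A solution for any cut-off can be extended by one bag to a solution for $I$.*
3. *If $I$ has a witness, then so does some cut-off at $A$.*

*Proof.* There are at most $2^L$ choices for $D$, so the first statement follows from Theorem 6.

The pair $(P,Q):=(R(S)\cup Y,\,V(G)\setminus R(S))$ is a separation with $P\cap Q=Y$, $A\subseteq P$, and $\bar A\subseteq Q$. By Lemma 11, $\Phi$ does not increase, while the sum of the counters drops by $d$. This proves the first property. The single bag $A\cup S$ is a partial decomposition of $G[P]$. It has size at most $L$ and contains both $A$ and $Y$. Thus, Lemma 4 gives the second property.

Now take a witness for $I$, and let $Y_0$ be the adhesion at $t_A$. Choose $D:=A\setminus Y_0$. Then $S_0:=Y_0\setminus A$ separates $D$ from $\bar A\cap V(H)$ in $H$. Let $S$ be given by Lemma 7. Since
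$$|S|\le|S_0|\le|X_{t_A}|-|A|\le L-|A|,$$
the sets $D$ and $S$ define a cut-off.

Shrink the bag of $t_A$ to $Y_0$, using Lemma 3(a). Each of the paths from Lemma 7 contains a vertex of $S_0$ and exactly one vertex of $S$, and its vertices outside $S$ lie in $R(S)$. View $G-R(S)$ as a minor of $G$, using these paths as branch sets for the vertices of $S$ and singletons otherwise, and apply Lemma 3(d). The bag of $t_A$ now contains $Y$ and has size at most $|Y_0|\le K$. All other ports remain in their leaves. After turning $Y$ into a clique by Lemma 3(c), we have a witness for the cut-off. ∎

### 3.3 Merging and growing

It remains to make progress when there is no split and all counters are smaller than $d$. Let $A$ and $B$ be two ports of such an instance $I$.

If $|A\cup B|\le L$, we may *merge* the two ports: we turn $A\cup B$ into a clique and replace $A$ and $B$ by the port $A\cup B$ with counter $d$. The value $\lambda$ of the other ports does not decrease, and two contributions of at least $L$ are replaced by one of at most $2L$. So $\Phi$ does not increase, and $\mu$ drops by at least $2d-d=d$.

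Given $w\in A$ and $w'\in B$, we may also *grow* the two ports at $(w,w')$. We add to $A$ an arbitrary vertex of $N_G(w)\setminus A$, if there is one. Likewise, we add to $B$ a vertex of $N_G(w')\setminus B$, if there is one. We then turn both sets into cliques and increase both counters by one. The growth is *valid* if both ports still have size at most $L$ and $\Phi$ has decreased, which can be tested in polynomial time. A valid growth decreases $\mu$ by at least $3-2=1$.

For both operations, a solution for the new instance is also a solution for $I$. The following lemma is the core of our argument. It shows that if no merge is correct, then growing is correct for many choices of $(w,w')$.

**Lemma 14.** *Let $I$ be a non-trivial instance that has a witness, has no split, and has all counters smaller than $d$. Then there are two ports $A$ and $B$ for which one of the following holds.*

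1. *They can be merged, and the resulting instance has a witness.*
2. *There are sets $D_A\subseteq A$ and $D_B\subseteq B$ of size at least $d$, such that for all $w\in D_A$ and $w'\in D_B$, growing at $(w,w')$ is valid and the resulting instance has a witness.*

*Proof.* Take a witness with as few nodes as possible. By Lemma 3(a), it has no ordinary leaf. For a port $A$, let $p_A$ be the neighbor of $t_A$, and let $D_A:=A\setminus X_{p_A}$. The vertices of $D_A$ are private to $t_A$. Call $A$ *ripe* if $|D_A|\ge d$.

Suppose first that two ports $A$ and $B$ are not ripe and that $p_A=p_B=:p$. Then $p$ is ordinary. Replace $t_A$ and $t_B$ by a single leaf at $p$ with bag $X_p\cup A\cup B$, which has size at most $K+2d$. The new adhesion $X_p$ contains both old adhesions, so it separates the new bag from all other bags. The sides of the other edges do not grow. By Lemma 3(c), we obtain a witness for the merged instance, and the first outcome holds. From now on, assume that there are no two such ports.

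**Claim 15.** *At least two ports are ripe.*

*Proof.* Suppose that there is no ordinary node. Then the tree is a single edge $t_At_B$. If $A$ were not ripe, we would have $|A\cup B|\le|X_{t_B}|+d\le L$, and $I$ would be trivial. The same applies to $B$.

Otherwise, observe that $A$ is ripe whenever $p_A$ is an ordinary node of degree two. If it were not, we could delete from $X_{t_A}$ the vertices outside $A\cup X_{p_A}$ and contract the edge $t_Ap_A$. The resulting leaf has bag $A\cup X_{p_A}$, of size less than $K+d$. By Lemma 3(a), this would be a witness with fewer nodes.

The ordinary nodes form a subtree. Suppose that it is a single node. If this node has degree two, both ports are ripe by the observation. If it has larger degree, then all ports but at most one are ripe by our assumption.

Finally, suppose that the subtree of ordinary nodes has two distinct leaves. Each of them is adjacent to the leaf of some port. If there is exactly one such port, it is ripe by the observation. If there are several, one of them is ripe by our assumption. This again gives two ripe ports. ◁

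Let $A$ and $B$ be ripe with $|A|\le|B|$, and let $w\in D_A$ and $w'\in D_B$. Note that $w\notin B$ and $w'\notin A$. Let $A'$ and $B'$ be the ports after growing at $(w,w')$.

By Lemma 3(b), we can add the new vertex of $A'$ to $X_{t_A}$. No adhesion changes, so $w'$ is still private, and we can also add the new vertex of $B'$ to $X_{t_B}$. Each of the two bags grows by at most one, which matches the increase of its counter. By Lemma 3(c), the grown instance has a witness. In particular, $|A'|,|B'|\le K+2d\le L$.

**Claim 16.** *There are at least $|A|+1$ disjoint paths from $A'$ to $B'$ in $G$.*

*Proof.* Let $S$ be a smallest set separating $A$ from $B$, and take a separation $(P,Q)$ with $P\cap Q=S$, $A\subseteq P$, and $B\subseteq Q$. As this is not a split, we have $P=S$ or $Q=S$. So $S$ contains $A$ or $B$, and by minimality it equals one of them. Hence $A$ is a smallest set separating $A$ from $B$. The only other possibility is $B$, in case $|B|=|A|$.

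We show that $A$ does not separate $A'$ from $B'$. The vertex $w$ has a neighbor outside $A$, since otherwise $A\setminus\{w\}$ would separate $A$ from $B$. Thus $A'$ contains a vertex $u\notin A$. The non-empty clique $B\setminus A$ lies in one component $C$ of $G-A$. There is no other component, since otherwise $(V(G)\setminus C,\,A\cup C)$ would be a split. So $G-A$ contains a path from $u$ to $B\setminus A$.

If $|B|=|A|$, the same argument shows that $B$ does not separate $A'$ from $B'$. Every set separating $A'$ from $B'$ also separates $A$ from $B$, and it therefore has more than $|A|$ vertices. The claim follows from Menger's theorem. ◁

By Claim 16, we have $\lambda(A')>|A|\ge\lambda(A)$. Growing does not decrease $\lambda$ for any port, since it only adds edges and enlarges ports. Hence $\Phi$ decreases, and the growth is valid. ∎

## 4 The approximation scheme

We now combine the four operations in Algorithm 1. Splitting may produce many instances, all of which must be solved. Repeating each of them $\Theta(\log n)$ times at every level of the recursion would be too expensive, so we let the number of repetitions depend on their relative sizes. Let $N:=2\lceil L/d\rceil^2$.

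**Algorithm 1.** Finding a solution for an instance.

```
procedure Solve(I)
 1  Apply splits until none is left, obtaining instances I_1, ..., I_r
 2  for j = 1, ..., r: run Branch(I_j) independently ⌈m(I)/m(I_j)⌉ times
 3  if every I_j was solved, join the solutions (Lemma 12) and return the result
 4  otherwise fail

procedure Branch(J)
 5  if J is trivial, return the union of its ports as a single bag
 6  if some port has counter d, choose one such port A and
 7      call Solve on every cut-off at A
 8  else, for every pair of ports A, B:
 9      if |A ∪ B| ≤ L, call Solve on the merged instance
10      if A and B are non-empty, repeat N times:
11          pick w ∈ A and w' ∈ B independently and uniformly at random
12          if growing at (w, w') is valid, call Solve on the grown instance
13  if some call succeeded, turn its output into a solution for J and return it
14  otherwise fail
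```

**Theorem 17.** *On an instance with $n$ vertices,* Solve *runs in time $2^{O(k^3/d^2)}n^{O(1)}$ and space polynomial in $n+k$. It either returns a solution or fails. If the instance has a witness, it fails with probability at most $1/2$.*

*Proof.* By the results of Section 3, every output is a solution. Splitting does not increase $\mu$, and every call made by Branch is on an instance with smaller $\mu$. We may therefore use induction on the positive integer $\mu(I)$. Write $m:=m(I)$ and $m_j:=m(I_j)$. By Lemma 12, we have $\sum_j m_j\le m$.

**Claim 18.** *If $I$ has a witness, then* Solve$(I)$ *fails with probability at most $1/2$.*

*Proof.* By Lemma 12, every $I_j$ has a witness. We show that one run of Branch$(I_j)$ succeeds with probability at least $1/2$. This is clear if $I_j$ is trivial.

If Step 7 is executed, or if the first outcome of Lemma 14 holds, then some call is made on an instance with a witness. This call succeeds with probability at least $1/2$ by induction.

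In the remaining case, consider the ports from the second outcome of Lemma 14. Each execution of Step 11 picks a pair from $D_A\times D_B$ with probability at least $(d/L)^2$, and the subsequent call then succeeds with probability at least $1/2$. All $N$ attempts fail with probability at most
$$\bigl(1-\tfrac12(d/L)^2\bigr)^N\le e^{-1}<\tfrac12 .$$

Since $2^{-i}\le 1/(2i)$ for all integers $i\ge1$, Solve$(I)$ fails with probability at most
$$\sum_j 2^{-\lceil m/m_j\rceil}\le\sum_j\frac{m_j}{2m}\le\frac12 .\qquad ◁$$

To bound the running time, let $b:=4\max\{8^{L/d},\,q^2(N+1)\}$.

**Claim 19.** Solve$(I)$ *leads to at most $b^{\mu(I)}m^2$ calls of* Solve*, including the initial one.*

*Proof.* One run of Branch$(I_j)$ makes either at most $8^L$ calls that decrease $\mu$ by at least $d$, or at most $q^2(N+1)$ calls that decrease $\mu$ by at least one. By induction and the choice of $b$, it leads to at most $\frac14b^{\mu(I)}m_j^2$ calls in total. Using $\lceil m/m_j\rceil\le 2m/m_j$, the overall number of calls is at most
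$$1+\sum_j\frac{2m}{m_j}\cdot\frac14\,b^{\mu(I)}m_j^2\;\le\;1+\frac12\,b^{\mu(I)}m^2\;\le\;b^{\mu(I)}m^2 .\qquad ◁$$

We have $L=O(k)$ and $q=O(k/d)$. It follows that $b=2^{O(k/d)}$ and $\mu(I)\le q(6L+3d)=O(k^2/d)$. Since $m\le n^2+1$, there are $2^{O(k^3/d^2)}n^{O(1)}$ calls.

A returned solution has at most $m(I)\mu(I)$ nodes. This follows by induction, as a trivial instance uses one node, a cut-off adds one node and decreases $\mu$, and no other operation adds nodes. Apart from its recursive calls, each call thus takes time $2^{O(k)}n^{O(1)}$ and polynomial space. The recursion has depth at most $\mu(I)$, so the total space is polynomial as well. ∎

Using this, we can prove the main result. We add the vertices one at a time, as in iterative compression [16], and repair the decomposition with Theorem 5.

*Proof of Theorem 1.* We may assume that $k\le n$. If $\varepsilon k<5$, we run the exact algorithm of [14, Theorem 1.1]. It finds a decomposition of width at most $k$, if one exists, in polynomial space and time $2^{O(k^2)}n^4=2^{O(k/\varepsilon)}n^4$. Otherwise, let $d:=\lfloor\varepsilon k/5\rfloor$. Then $d\ge\varepsilon k/10$ and
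$$L-1=k+5d\le(1+\varepsilon)k .$$

Order the vertices as $v_1,\dots,v_n$, and let $G_i:=G[\{v_1,\dots,v_i\}]$. For each $i$ we compute a tree decomposition of $G_i$ with bags of size at most $L$, starting with a single bag for $G_1$. Throughout, we contract tree edges for which one bag contains the other. This keeps the number of nodes at most $n$ and creates no new bags.

Given the decomposition of $G_{i-1}$, add $v_i$ to all bags. While there is a bag $W$ of size $L+1$, do the following. For every partition of $W$ into at most $q$ sets of size at most $2d$, form the instance on $G_i$ described in Lemma 10, and run Solve on it $3n$ times. If all runs fail, the algorithm fails. Otherwise, we obtain a partial decomposition of $G_i$ whose bags cover $W$ and have size at most $L=|W|-1$. This is a tree decomposition of width at most $|W|-2$ of the torso of a superset of $W$. We apply Theorem 5 to reduce the number of bags of size $L+1$.

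There are at most $n^2$ such repairs in total. If $G$ has treewidth at most $k$, then by Lemma 10 and Theorem 17 each repair fails with probability at most $2^{-3n}$. The overall failure probability is at most $n^22^{-3n}\le2^{-n}$.

Each repair considers at most $q^{L+1}=2^{O(k\log(2/\varepsilon))}$ partitions. Each run of Solve takes time $2^{O(k^3/d^2)}n^{O(1)}=2^{O(k/\varepsilon^2)}n^{O(1)}$ and polynomial space. This gives the claimed bounds. ∎

### 4.1 Consequences

The treewidth need not be known in advance, since we can apply Theorem 1 for $k=0,1,2,\dots$ and stop at the first success.

**Corollary 20.** *There is a randomized algorithm that, given a graph $G$ of unknown treewidth $k$ and $0<\varepsilon\le1$, with probability at least $1-2^{-n}$ outputs a tree decomposition of width at most $(1+\varepsilon)k$ within time $2^{O(k/\varepsilon^2)}n^{O(1)}$. In particular, treewidth has a randomized polynomial-time approximation scheme on graphs of treewidth $O(\log n)$.*

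For comparison, the bound $k^{O(k/\varepsilon)}n^4$ from [14] is polynomial only for $k=O(\log n/\log\log n)$. More generally, our exponent is asymptotically smaller than theirs whenever $1/\varepsilon=o(\log k)$.

## 5 Conclusion

We have shown that for every fixed $\varepsilon>0$, treewidth can be $(1+\varepsilon)$-approximated in randomized time $2^{O(k)}n^{O(1)}$ and polynomial space. The algorithm allows errors only in designated leaves of an optimal decomposition, and it cuts off each such leaf before its error becomes too large.

Randomness is used only to hit the sets $D_A$ and $D_B$ of Lemma 14, and we do not know how to make this step deterministic at the same cost. Furthermore, the quadratic dependence on $1/\varepsilon$ comes from the $O(1/\varepsilon^2)$ cut-offs along a branch of the recursion. It would be interesting to know whether it can be reduced to a near-linear one. Our method needs an additive slack proportional to $k$ to run in single-exponential time, so it does not answer the exact question of Downey and Fellows.
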